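\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\supp}{supp}

\title[Geometric control on polygons]{The geometric control condition on polygons and on Euclidean surfaces with conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for the observability of the wave equation, in a prescribed time, on an arbitrary polygon or compact Euclidean surface with conical singularities. The condition involves only the trajectories that miss the vertices. Nothing is assumed about the angles, about collinear vertices, or about diffracted rays. This extends to polygons the theorems of Bardos, Lebeau and Rauch \cite{BLR} and of Burq and G\'erard \cite{BG}. The main step is to show that the support of a semiclassical measure contains a limit of non-diffractive geodesics, using a decomposition that resembles the moving conical point method of Ford, Hassell and Hillairet \cite{FHH}.
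\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In this article we determine from where, and in what time, waves on a polygon can be observed. For example, let $\Omega$ be any polygon and let $a\geq0$ be continuous on $\overline\Omega$. We show that the solutions of the Dirichlet wave equation satisfy
\begin{equation}\label{obs}
E(u):=\|\partial_tu\|^2+\|\nabla u\|^2\leq C\int_0^T\!\!\int a\,|\partial_tu|^2\,dx\,dt,
\end{equation}
with $C$ independent of $u$, if and only if
\begin{equation}\label{gcc}
\inf_\gamma\int_0^Ta(\gamma(t))\,dt>0,
\end{equation}
where $\gamma$ runs over the billiard trajectories that meet no vertex.

\subsection{Background}
Inequality \eqref{obs} is dual to exact controllability \cite{Li}. In smooth geometries it is governed by the geometric control condition: every ray must meet the region of observation. Necessity goes back to Ralston \cite{Ra}. Sufficiency is due to Rauch and Taylor \cite{RT} on closed manifolds and to Bardos, Lebeau and Rauch \cite{BLR} in the presence of a boundary. Burq and G\'erard \cite{BG} obtained an exact equivalence for continuous weights.

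Polygons were studied by Grisvard \cite{Gr} with multipliers, a method that requires observation regions of a special form. The closest earlier work is that of Burq \cite{Bu}, who used defect measures to give sufficient conditions for boundary control in plane domains with corners. To our knowledge, a necessary and sufficient condition valid for every polygon has not been available.

There are two reasons to doubt that \eqref{gcc} is sufficient. The first is focusing. A vertex emits a diffracted wave in all directions \cite{CT}, and this wave is weaker than the incident one only under a non-focusing hypothesis \cite{MW}. An inequality for all solutions cannot make such a hypothesis.

The second is repeated geometric diffraction. A ray that hits a vertex has two geometric continuations, one for each side on which a nearby ray can pass. A wave that meets several collinear vertices is split at each of them, and it can follow any sequence of sides. A straight line changes side at most once. Thus \eqref{gcc} says nothing about most of the paths that carry energy, and it is not enough to propagate a support through one vertex at a time. Collinear vertices are excluded in the resolvent estimates of Baskin and Wunsch \cite{BW}. The propagator after two geometric diffractions is described in \cite{FHH}.

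\subsection{ESCSs and their geodesics}
Throughout, $X$ is a compact, connected, oriented Euclidean surface with conical singularities (ESCS). It is flat outside a finite nonempty set $P$, and near $p\in P$ the metric is $dr^2+r^2d\theta^2$ with $\theta\in S_p=\R/\alpha_p\Z$. The angles $\alpha_p>0$ are arbitrary. We put $X^\circ=X\setminus P$ and denote by $\Delta\geq0$ the Friedrichs Laplacian.

A \emph{polygon} is a bounded connected open set whose boundary consists of finitely many disjoint simple closed polygonal curves. Its double is an ESCS. Odd and even functions on the double give the Dirichlet and Neumann problems, and geodesics project to billiard trajectories.

A \emph{regular geodesic} is a unit speed geodesic in $X^\circ$. A \emph{limit geodesic} is a path which, on each compact interval, is a uniform limit of regular geodesics. In a polygon we speak of regular and limit trajectories. By the Arzel\`a--Ascoli theorem, \eqref{gcc} holds exactly when every limit geodesic of length $T$ meets $\{a>0\}$.

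\subsection{Main results}

\begin{theorem}\label{thm:interior}
Let $T>0$ and let $a\geq0$ be continuous on $X$. Then \eqref{obs} holds for all finite energy solutions of $\partial_t^2u+\Delta u=0$ if and only if \eqref{gcc} holds, the infimum being over regular geodesics. The same is true on any polygon, with Dirichlet or Neumann conditions.
\end{theorem}

Haraux \cite{Ha} showed that \eqref{obs} holds for some $T$ if and only if the damped equation $\partial_t^2u+\Delta u+a\,\partial_tu=0$ has uniform exponential decay of energy. So this decay is equivalent to the validity of \eqref{gcc} for some $T$.

The next result determines the control time from the boundary.

\begin{theorem}\label{thm:boundary}
Let $\Omega$ be a polygon, and let $b\geq0$ be continuous on $\partial\Omega$ and vanish near the vertices. If every limit trajectory $\gamma:[0,T]\to\overline\Omega$ hits $\{b>0\}$ transversally at some time in $(0,T)$, then Dirichlet waves satisfy
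\begin{equation}\label{bobs}
E(u)\leq C\int_0^T\!\!\int_{\partial\Omega}b\,|\partial_nu|^2\,ds\,dt.
\end{equation}
Conversely, \eqref{bobs} implies that every limit trajectory has such a hit at some time in $[0,T]$.
\end{theorem}

Both theorems rest on a statement about semiclassical measures. We call \emph{packet} a sequence $u_n(t)=e^{-it\sqrt\Delta}f_n$ such that, for some $\lambda_n\to\infty$,
\begin{equation}\label{packet}
\|f_n\|=1,\qquad \sup_n\|(\sqrt\Delta-\lambda_n)^kf_n\|<\infty\quad\text{for every }k.
\end{equation}
Along a subsequence, a packet has a semiclassical measure $\mu$ on $\R\times S^*X^\circ$; see Section~\ref{sec:fields}.

\begin{theorem}\label{thm:support}
Let $\mu$ be the measure of a packet and let $T>0$. There is a limit geodesic $\gamma:[0,T]\to X$ such that $(t,\gamma(t),\dot\gamma(t))\in\supp\mu$, except at the finitely many times when $\gamma(t)\in P$.
\end{theorem}

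This also applies to eigenfunctions.

\begin{theorem}\label{thm:eigen}
Let $\omega\subset X$ be open and nonempty. Suppose that every limit geodesic $\R\to X\setminus\omega$ is regular and periodic. Then
\begin{equation}\label{hautus}
\|f\|\leq C\big(\|(\Delta-z)f\|+\|f\|_{L^2(\omega)}\big),\qquad z\in\R,\quad f\in\operatorname{Dom}\Delta.
\end{equation}
\end{theorem}

In particular, normalized eigenfunctions have mass bounded below in $\omega$. By \cite{BZ,Mi}, \eqref{hautus} is equivalent to the observability of the Schr\"odinger equation from $\omega$ in some time. A neighbourhood of $P$ satisfies the hypothesis (see \cite{GKT,HHM}). In that case the bound for eigenfunctions is due to Hassell, Hillairet and Marzuola \cite{HHM}, with versions for polyhedra in \cite{CGM,QD}. Here $\omega$ need not contain any conical point.

We now describe the method. For comparison, in \cite[Section 2]{FHH} a conical point is slid along a half-line transverse to a ray. The derivative of the wave with respect to the displacement is purely diffractive, so the effect of the point is a superposition of spherical waves issuing from the half-line. The scattering matrix of the cone gives a similar decomposition for all the points on a line at once, and we use only one fact: the sources lie on \emph{one side} of the line. This forces the wave to vanish on the other side between two times at which it vanishes there. It also makes the amplitude of a focusing wave analytic.

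\begin{remark}
Our arguments use compactness and give no value for $C$. They also use flatness and dimension two; we do not treat curved sides or polyhedra.
\end{remark}

\subsection{Organisation of the paper}
Section~\ref{sec:chains} contains the geometry and combinatorics. In Section~\ref{sec:model} we study a model for any number of geometric diffractions. Section~\ref{sec:fields} attaches incoming and outgoing fields to each conical point. In Section~\ref{sec:proof} we rule out focusing, reduce to the model, and prove Theorem~\ref{thm:support}. The other theorems are deduced in Section~\ref{sec:control}, with the help of an abstract lemma proved in the Appendix.

We use the standard semiclassical calculus \cite{Zw} freely. We fix an even $\psi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and write $D=-i\partial$.

\section{Legs, chains and limit geodesics}\label{sec:chains}

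\subsection{Definitions}
Fix $T>0$. We identify a regular geodesic with its lift $\{(t,\gamma(t),\dot\gamma(t))\}$. Let $K\subset\R\times S^*X^\circ$ be a closed set such that each regular geodesic is contained in $K$ or disjoint from it.

A \emph{leg} is a regular geodesic which is maximal among those defined on subintervals of $(0,T)$. It is \emph{dark} if it is disjoint from $K$. A leg $e$ that ends at a time $t<T$ arrives at some $p\in P$, along a ray of polar angle $\theta$. For $\sigma=\pm$, its \emph{$\sigma$-successor} is the leg $e'$ that leaves $p$ at time $t$ with angle $\theta+\sigma\pi$. We then call $e$ the $\sigma$-predecessor of $e'$, and $(e,e',\sigma)$ a \emph{passage} at time $t$.

Taking $\sigma$-successors and $\sigma$-predecessors repeatedly, we obtain the \emph{$\sigma$-chain} through $e$. It is a path on $[0,T]$ with finitely many legs, since segments joining conical points have length bounded below. The chain of a passage $(e,e',\sigma)$ is the $\sigma$-chain through $e$ and $e'$.

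\begin{lemma}\label{lem:geometry}
\textup{(a)} The path that follows the $\sigma$-chain up to a leg $e$, and the $\sigma'$-chain from $e$ on, is a limit geodesic.

\textup{(b)} Let $e$ arrive at $p$ at time $t<T$ with angle $\theta$. If its $\sigma$-chain has a dark leg at or before $e$, then the leg arriving at $p$ at time $t$ with angle $\theta+\sigma\phi$ is dark for all small $\phi>0$. The same holds for legs leaving $p$, with ``after'' in place of ``before'' and with the angle $\theta-\sigma\phi$.
\end{lemma}

\begin{proof}
We use the rectangle with slits of \cite[Section 4]{FHH}. Consider a path with passages of signs $\sigma_k$ at times $t_k$. Let $x$ be arclength along it and $y$ the signed distance to its right. These coordinates give a local isometry into $X^\circ$ from a thin neighbourhood of $[0,T]\times\{0\}$ with the slits
\[
\{(t_k,-\sigma_ks):s\geq0\}
\]
removed. If the initial or final point is conical, we put a slit there too, with sign $\sigma$ or $\sigma'$ respectively.

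For (a), the lines $y=\sigma\delta$ avoid the slits if $\sigma=\sigma'$. Otherwise the lines $y=\sigma'\delta(x-t_*)$ do, where $t_*$ is a time interior to $e$. Let $\delta\downarrow0$.

For (b), the ray of angle $\theta+\sigma\phi$ lies in $\{\sigma y>0\}$. It is therefore regular, and it passes close to the dark leg. Since $K$ is closed, it leaves $K$ when $\phi$ is small.
\end{proof}

\subsection{Consequences of geometric control}
Until the end of Section~\ref{sec:model} we assume:
\begin{equation}\label{H}
\text{every path as in Lemma~\ref{lem:geometry}(a) contains a dark leg.}\tag{H}
\end{equation}
Call $e$ \emph{past-dark} if both chains through $e$ have a dark leg at or before $e$. Call it \emph{future-dark} if both have a dark leg at or after $e$. A dark leg has both properties. Hypothesis \eqref{H} says precisely that
\begin{equation}\label{dichotomy}
\text{every leg is past-dark or future-dark.}
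\end{equation}
A passage $(e,e',\sigma)$ is \emph{enclosed} if its chain has a dark leg at or before $e$ and a dark leg at or after $e'$.

\begin{lemma}\label{lem:three}
Every passage $(e,e',\sigma)$ satisfies one of the following:
\begin{enumerate}
\item $e$ is past-dark;
\item $e'$ is future-dark;
\item the passage is enclosed, the $(-\sigma)$-successor of $e$ is future-dark, and the $(-\sigma)$-predecessor of $e'$ is past-dark.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) and (2) fail. Then neither leg is dark, $e$ is future-dark and $e'$ is past-dark. Hence the passage is enclosed. Since $e$ is not past-dark, its $(-\sigma)$-chain has no dark leg at or before $e$. The $(-\sigma)$-successor of $e$ is therefore either dark or not past-dark, and in both cases it is future-dark. The last assertion follows by reversing time.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\mathcal E$ be a set of legs closed under successors and predecessors. Suppose that some of its legs and passages are called \emph{null}, in such a way that:
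\begin{enumerate}
\item dark legs and enclosed passages are null;
\item a passage is null if one of its two legs is null;
\item a leg is null if, at one of its ends, there are passages and both are null.
\end{enumerate}
Then every leg of $\mathcal E$ is null.
\end{lemma}

\begin{proof}
Suppose that $e'$ is past-dark and not null. It is not dark, so it has predecessors. By (3) some passage $(e,e',\sigma)$ is not null, and by (2) $e$ is not null. The chain of this passage has a dark leg before $e$. Since the passage is not enclosed, the chain has no dark leg at or after $e$. Thus $e$ is not future-dark, and by \eqref{dichotomy} it is past-dark. Repeating the argument gives an infinite sequence of consecutive legs in $(0,T)$, which is impossible. Future-dark legs are treated by reversing time.
\end{proof}

\section{A model for repeated geometric diffraction}\label{sec:model}

At distances of order $\lambda^{-1/2}$ from a ray, a wave of frequency $\lambda$ is described by the one-dimensional Schr\"odinger equation. This is the Fresnel approximation, which is commonly used for multiple forward diffraction; see for instance \cite{BS}. Here we study the resulting model. It is derived from the wave equation in Section~\ref{sec:proof}.

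On $L^2(\R_y)$ put
\[
V(t)=e^{it\partial_y^2/2},\qquad Y_t=V(-t)\,y\,V(t)=y+tD_y,\qquad \Pi^t_\sigma=\one(\sigma Y_t>0).
\]

\begin{proposition}\label{prop:model}
Assume \eqref{H}, and let $\mathcal E$ be a countable set of legs closed under successors and predecessors. For $e\in\mathcal E$ let $w_e=(w_{e,n})_n$ be a bounded sequence in $L^2(\R)$. Suppose that, in norm as $n\to\infty$,
\begin{align}
w_e&\to0&&\text{if $e$ is dark},\label{M1}\\
\Pi^t_\sigma(w_{e'}-w_e)&\to0&&\text{if $(e,e',\sigma)$ is a passage at time $t$}.\label{M2}
\end{align}
Then $\|w_e\|\to0$ for every $e\in\mathcal E$.
\end{proposition}

\subsection{Moving the conical points}
Consider a passage $(e,e',\sigma)$ at time $t$ and put $g=w_{e'}-w_e$. Sliding the conical point a distance $s$ along its slit replaces the outgoing wave by
\[
w^s=w_e+\one(\sigma Y_t<-s)\,g.
\]
By \eqref{M2}, $w^0=w_{e'}+o(1)$, while $w^\infty=w_e$ is the freely propagated wave. The derivative $\partial_sw^s$ is a multiple of $V(-t)\delta_{-\sigma s}$, the wave emitted by the displaced point. Its integral over $s\geq0$ is $-\Pi^t_{-\sigma}g$.

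Now let $e_0,\dots,e_k$ be consecutive legs of a $\sigma$-chain, with passages at times $t_1<\dots<t_k$. Moving all the points away gives
\begin{equation}\label{moving}
w_{e_k}=w_{e_0}+\sum_{j=1}^k\Pi^{t_j}_{-\sigma}\,g_j+o(1),\qquad g_j=w_{e_j}-w_{e_{j-1}}.
\end{equation}
All the sources lie in $\{\sigma y\leq0\}$. We use this three times: for the weak limits, for the part of the wave at bounded distance from a conical point, and for the remainder.

\subsection{Weak limits}

\begin{lemma}\label{lem:weak}
Every $w_e$ tends weakly to $0$.
\end{lemma}

\begin{proof}
Pass to any subsequence along which each $w_e$ has a weak limit $W_e$. Call a leg null if $W_e=0$. Call a passage null if $\Pi^t_\sigma W_e$, which equals $\Pi^t_\sigma W_{e'}$, is zero. By Lemma~\ref{lem:descent} it suffices to show that an enclosed passage is null.

Choose dark legs on its chain, one on each side of the passage. Let $e(t)$ be the leg of the chain at time $t$. Between the two dark legs put
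\[
v(t,y)=\big(V(t)W_{e(t)}\big)(y),\qquad\sigma y>0,
\]
and put $v=0$ at all other times. By \eqref{M1} and \eqref{M2}, $v$ is continuous and compactly supported in $t$, with values in $L^2(\{\sigma y>0\})$. Hence it solves $i\partial_tv=-\frac12\partial_y^2v$ on the whole half-plane, in the sense of distributions. The transform $\hat v(\tau,\cdot)=\int e^{i\tau t}v(t,\cdot)\,dt$ is square integrable on the half-line and satisfies $\partial_y^2\hat v=-2\tau\hat v$. It therefore vanishes for $\tau>0$. It is entire in $\tau$, so $v=0$.
\end{proof}

\subsection{Bounded distance from a conical point}
Let $Q_\pm=\one(\pm D_y>0)$. For $s\neq t$ and $M>0$, the operators
\begin{equation}\label{compact}
[Q_\pm,\psi(Y_t/M)]\quad\text{and}\quad\big(\Pi^s_\sigma-Q_{\sigma\operatorname{sgn}(s-t)}\big)\psi(Y_t/M)
\end{equation}
are Hilbert--Schmidt. To see this, conjugate by $V(t)$ to reduce to $t=0$. Off the diagonal, $Q_\pm$ has kernel $\pm i/(2\pi(y-y'))$, which gives the first claim. Also
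\[
\Pi^s_\sigma=e^{-iy^2/2s}\,Q_{\sigma\operatorname{sgn}s}\,e^{iy^2/2s}.
\]
So the second operator has a kernel of modulus
\[
\frac{|e^{-i(y^2-y'^2)/2s}-1|}{2\pi|y-y'|}\,\psi(y'/M)\leq\frac{C\,\psi(y'/M)}{1+|y|}.
\]

\begin{lemma}\label{lem:near}
If $e$ begins or ends at a time $t\in(0,T)$, then $\psi(Y_t/M)w_e\to0$ in norm for every $M$.
\end{lemma}

\begin{proof}
Fix $t$ and $M$, and write $z_e=\psi(Y_t/M)w_e$. It suffices to show that $\Pi^t_\sigma z_e\to0$ for every passage $(e,e',\sigma)$ at time $t$, because $\Pi^t_\sigma(z_{e'}-z_e)\to0$ and $\Pi^t_++\Pi^t_-=1$.

Suppose that the $\sigma$-chain has a dark leg at or before $e$. By \eqref{moving}, $w_e=\sum\Pi^{t_j}_{-\sigma}g_j+o(1)$ with $t_j<t$. By Lemma~\ref{lem:weak}, $g_j\rightharpoonup0$. By \eqref{compact} and its adjoint, $\psi(Y_t/M)\Pi^{t_j}_{-\sigma}$ differs from $Q_\sigma\psi(Y_t/M)$ by a compact operator. Hence
\begin{equation}\label{past}
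Q_{-\sigma}z_e\to0.
\end{equation}
In the same way, a dark leg at or after $e'$ on the $\sigma$-chain gives
\begin{equation}\label{future}
Q_\sigma z_{e'}\to0.
\end{equation}
Using both signs, we find that $z\to0$ for every past-dark leg ending at time $t$, and for every future-dark leg beginning at time $t$. This settles cases (1) and (2) of Lemma~\ref{lem:three}.

In case (3), it shows that $z\to0$ for the $(-\sigma)$-successor of $e$ and for the $(-\sigma)$-predecessor of $e'$. So $\Pi^t_{-\sigma}z_e$ and $\Pi^t_{-\sigma}z_{e'}$ both tend to $0$, and therefore $z_e-z_{e'}\to0$. The passage is enclosed, so \eqref{past} and \eqref{future} both hold. Adding them gives $z_e\to0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:model}}
This time call a leg null if $\|w_e\|\to0$, and a passage null if $\|\Pi^t_\sigma w_e\|\to0$. By Lemma~\ref{lem:descent} we must show that an enclosed passage $(e,e',\sigma)$, at time $t$, is null.

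The functions $\chi_\pm(y)=(1-\psi(y))\one(\pm y>0)$ are smooth. By Lemma~\ref{lem:near}, we may replace $\Pi^s_\pm$ by $\chi_\pm(Y_s/M)$ on any leg with an end at time $s$. Formula \eqref{moving} then gives, for each $M$,
\[
w_e=\sum_{t_j<t}\chi_{-\sigma}(Y_{t_j}/M)g_j+o(1),\qquad
w_{e'}=-\sum_{t_k>t}\chi_{-\sigma}(Y_{t_k}/M)g_k+o(1).
\]
Moreover $\|\Pi^t_\sigma w_e\|^2=\langle\chi_\sigma(Y_t/M)w_e,w_{e'}\rangle+o(1)$. Therefore
\begin{equation}\label{triple}
\limsup_n\|\Pi^t_\sigma w_e\|^2\leq C\sum_{t_j<t<t_k}\big\|\chi_{-\sigma}(Y_{t_k}/M)\,\chi_\sigma(Y_t/M)\,\chi_{-\sigma}(Y_{t_j}/M)\big\|,
\end{equation}
with $C$ independent of $M$.

After dilating $y$ by $M$, the operator $\chi_\pm(Y_s/M)$ is the Weyl quantization of $\chi_\pm(y+s\eta)$ with semiclassical parameter $M^{-2}$. These symbols are bounded with all their derivatives. The product of the three symbols in \eqref{triple} is zero, because $y+t\eta$ lies between $y+t_j\eta$ and $y+t_k\eta$. The right side of \eqref{triple} is thus $O(M^{-2})$, and we let $M\to\infty$.\qed

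\section{The fields at a conical point}\label{sec:fields}

\subsection{The measure of a packet}
Let $u=u_n$ be a packet. We omit the index $n$ and put $h=1/\lambda$. By \eqref{packet}, after changing $f$ by $O(h^\infty)$ we may assume that it is a combination of eigenfunctions whose frequencies $\tau_j$ satisfy $|\tau_j-\lambda|\leq\sqrt\lambda$. There are $O(h^{-2})$ of these.

The functions $t\mapsto e^{i\lambda t}u(t)$ are uniformly Lipschitz in $L^2$. Along a subsequence, $u(t)$ therefore has a semiclassical measure $\mu_t$ for every $t$. It is carried by $S^*X^\circ$, is weakly continuous in $t$, and is transported along regular geodesics. We put $\mu=dt\,\mu_t$ and $K=\supp\mu$. This set has the property required in Section~\ref{sec:chains}.

Choose $r_0$ so that the balls of radius $4r_0$ about the points of $P$ are disjoint balls of cones.

\begin{lemma}\label{lem:nonzero}
We have $\mu_t\neq0$ for every $t$.
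\end{lemma}

\begin{proof}
If $\mu_t=0$, then $u(t)$ and $h\nabla u(t)$ tend to $0$ in $L^2_{\mathrm{loc}}(X^\circ)$. Near $p\in P$ let $g=\psi(r/r_0)u(t)$. Since $h\nabla g$ is bounded in $L^2$, we get $\|rh\partial_rg\|\to0$. Also $\|(\Delta-\lambda^2)g\|=O(\lambda)$. Rellich's identity in dimension two reads
\[
\lambda^2\|g\|^2=\operatorname{Re}\big\langle(\Delta-\lambda^2)g,\,r\partial_rg\big\rangle.
\]
(The boundary terms on $r=\varepsilon$ vanish along a sequence $\varepsilon\to0$, because $g\in H^1$.) Thus $g\to0$ for each $p$, which contradicts $\|u(t)\|\to1$.
\end{proof}

\subsection{Incoming and outgoing fields}
Since $\Delta$ is the Friedrichs extension, separation of variables near $p$ gives
\[
u(t,r,\theta)=\sum_j\sum_{\nu\in(2\pi/\alpha_p)\Z}c_{j\nu}\sqrt{2\pi\tau_j}\,J_{|\nu|}(\tau_jr)\,e^{i\nu\theta-i\tau_jt},\qquad r<4r_0.
\]
Put $\beta_0=r_0/100$. The \emph{incoming} and \emph{outgoing fields} at $p$ are
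\[
A_p(t,\theta)=\sum_{j,\nu}\psi(h\nu/\beta_0)\,c_{j\nu}\,e^{i\pi|\nu|/2}e^{i\nu\theta-i\tau_jt},\qquad B_p=e^{-i\pi|D_\theta|}A_p.
\]
Up to a constant, $e^{-i\pi|D_\theta|}$ is the scattering matrix of the cone; see \cite{CT} and \cite[Appendix B]{FHH}. Write $A_p=A_p^++A_p^-$, where the two terms contain the modes $\nu\geq0$ and $\nu<0$. Then
\begin{equation}\label{scatter}
B_p(t,\theta)=A_p^+(t,\theta-\pi)+A_p^-(t,\theta+\pi),
\end{equation}
and consequently
\begin{equation}\label{onesided}
B_p(t,\theta+\sigma\pi)-A_p(t,\theta)=A_p^{-\sigma}(t,\theta+2\sigma\pi)-A_p^{-\sigma}(t,\theta).
\end{equation}
The mode $\nu$ corresponds to lines passing at distance $h\nu$ to the right of $p$. So \eqref{onesided} says that the correction to free propagation is carried by the lines that cross the slit. It is the exact counterpart of \eqref{moving}.

We denote by $\beta$ the semiclassical variable dual to the angle.

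\begin{lemma}\label{lem:fields}
\textup{(a)} The functions $e^{i\lambda t}A_p$ and $e^{i\lambda t}B_p$, and their first $t$-derivatives, are bounded in $L^2(S_p)$ uniformly in $t$ and $n$. Hence, along a subsequence, $A_p(t,\cdot)$ and $B_p(t,\cdot)$ have semiclassical measures $m^\inn_{p,t}$ and $m^\out_{p,t}$ for every $t$, weakly continuous in $t$.

\textup{(b)} If the leg leaving $p$ at time $t\in(0,T)$ with angle $\theta$ is dark, then $(\theta,0)\notin\supp m^\out_{p,t}$. If $m^\out_{p,t}(\{\beta=0\})=0$ for all $t\in(0,T)$, then the union of the legs leaving $p$ at these times is $\mu$-null. The same holds for arriving legs and $m^\inn_{p,t}$.

\textup{(c)} Suppose that a regular segment of length $\ell$ leaves $p$ with angle $\theta_p$ and arrives at $q\in P$ with angle $\theta_q$. For each $t$, the function
\[
\phi\longmapsto B_p(t,\theta_p+\phi)-A_q(t+\ell\cos\phi,\theta_q+\phi)
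\]
has no semiclassical wavefront set at $(\phi,\beta)=(0,0)$.
\end{lemma}

\begin{proof}
Let $\chi$ be an even cutoff, equal to $1$ for $|\phi|\leq\pi/4$ and supported in $|\phi|<\pi/3$. For $|\nu|\leq z/10$ we have, uniformly as $z\to\infty$,
\begin{equation}\label{bessel}
J_{|\nu|}(z)=\frac1{2\pi}\sum_\pm e^{\mp i\pi|\nu|/2}\int\chi(\phi)e^{\pm iz\cos\phi+i\nu\phi}\,d\phi+O(z^{-\infty}).
\end{equation}
Indeed, Schl\"afli's formula expresses $2\pi J_{|\nu|}(z)$ as the integral of $e^{-iz\sin w+i|\nu|w}$ along the broken line through $-\pi+i\infty$, $-\pi$, $\pi$, $\pi+i\infty$. The phase is stationary only near $\pm\pi/2$, and elsewhere we integrate by parts along the contour.

Stationary phase in \eqref{bessel} gives $\int_{r_0}^{3r_0}J_{|\nu|}(\tau_jr)^2\,dr\geq ch$ for $|h\nu|\leq2\beta_0$. So the corresponding $c_{j\nu}$ are bounded, and we may sum \eqref{bessel} over $j$ and $\nu$. For $r_0\leq r\leq3r_0$ this yields, modulo $O(h^\infty)$,
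\begin{multline}\label{representation}
\psi(hD_\theta/\beta_0)u=\frac1{\sqrt{2\pi}}\int\chi(\phi-\theta)\,|D_t|^{1/2}\Big[B_p\big(t-r\cos(\phi-\theta),\phi\big)\\
+A_p\big(t+r\cos(\phi-\theta),\phi\big)\Big]\,d\phi.
\end{multline}

We compare this with a wave in the plane. Let $\mathbf e_\phi=(\cos\phi,\sin\phi)$ and $\mathbf e_\phi^\perp=(-\sin\phi,\cos\phi)$, and put
\[
\mathcal WF(t,x)=\frac1{\sqrt{2\pi}}\int_{-\pi}^{\pi}|D_t|^{1/2}F(t-x\cdot\mathbf e_\phi,\phi)\,d\phi.
\]
On functions with negative time frequencies, $F\mapsto\mathcal WF(t,\cdot)$ is composed of a Fourier transform in time, a passage from polar to Cartesian coordinates, and the free half-wave group applied after an inverse Fourier transform. It is a unitary Fourier integral operator. At frequency $hD_t=-1$, it sends the point with time $s$, angle $\phi$ and angular frequency $\beta$ to the line
\begin{equation}\label{line}
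t\longmapsto(t-s)\mathbf e_\phi-\beta\,\mathbf e_\phi^\perp.
\end{equation}

Consider a covector over $r=2r_0$ that makes an angle less than $\pi/8$ with the outward radius. The $A_p$ term in \eqref{representation} is microlocally negligible there, and $\chi=1$ near the relevant value of $\phi$. In a flat chart centred at $p$ we therefore have, microlocally near this covector,
\begin{equation}\label{compare}
\psi(hD_\theta/\beta_0)u=\mathcal WB_p+O(h^\infty),
\end{equation}
where $B_p$ is cut off to a neighbourhood of the relevant times and angles. Every line \eqref{line} with $|\beta|\leq2\beta_0$ contains such a covector. If $|\beta|<\beta_0$, the left side of \eqref{compare} may be replaced by $u$. The same statements hold for $A_p$ near inward covectors, with $\mathbf e_\phi$ replaced by $-\mathbf e_\phi$.

The ellipticity of $\mathcal W$ and a microlocal partition of unity now give
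\[
\|B_p\|_{L^2((t,t+1)\times S_p)}\leq C\|f\|,
\]
uniformly in $t$ and for all $f$ in our spectral window. Apply this to $(\sqrt\Delta-\lambda)^kf$ for $k\leq2$, and use the Sobolev inequality in $t$. This proves (a) for $B_p$, and hence for $A_p$.

By \eqref{compare} and Egorov's theorem, near these covectors and for $|\beta|<\beta_0$ we have
\[
\mu=dt\,ds\,m^\out_{p,s}(d\phi\,d\beta)
\]
in the coordinates $(t,s,\phi,\beta)$ of \eqref{line}. Since $\mu$ is invariant along regular geodesics and $m^\out_{p,s}$ is continuous in $s$, this proves (b).

For (c), develop the segment onto the first axis with $p$ at the origin. At distance $2r_0$ from $p$, the wave $u$ agrees microlocally with $\mathcal W[B_p(t,\theta_p+\phi)]$. By propagation of singularities, it does so along the whole open segment. At distance $2r_0$ from $q$, it agrees microlocally with
\[
\mathcal W[A_q(t,\theta_q+\phi)](t,x-\ell\mathbf e_0)=\mathcal W[A_q(t+\ell\cos\phi,\theta_q+\phi)](t,x).
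\]
By ellipticity, the difference in (c) has no wavefront set on $\{\phi=\beta=0\}$ as a function of $(t,\phi)$. Its time frequency is confined to $hD_t=-1+o(1)$, so we may restrict it to a fixed $t$.
\end{proof}

\section{The support of a semiclassical measure}\label{sec:proof}

In this section we assume that $K=\supp\mu$ satisfies \eqref{H}, and we derive a contradiction.

\subsection{Absence of focusing}

\begin{lemma}\label{lem:focus}
For $p\in P$ and $0<t<T$, the fields $A_p(t,\cdot)$ and $B_p(t,\cdot)$ tend weakly to $0$.
\end{lemma}

\begin{proof}
Let $A=A^++A^-$ and $B$ be their weak limits along a subsequence. These are related by \eqref{scatter}. The function $A^\sigma$ is the $L^2$ boundary value of a function holomorphic in $\sigma\operatorname{Im}\theta>0$.

If the leg arriving with angle $\theta$ is dark, then $A=0$ near $\theta$. Indeed, by Lemma~\ref{lem:fields}(b), $\psi(hD_\theta/\delta)A_p(t,\cdot)$ tends to $0$ near $\theta$ for small $\delta$, while it tends weakly to $A$. The same holds for $B$ and dark legs leaving $p$.

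Now let $e$ be any leg arriving at $p$ at time $t$, with angle $\theta$. We claim that $A^\sigma$ is real analytic near $\theta$. Apply Lemma~\ref{lem:three} to the passage $(e,e',\sigma)$.

In case (1), Lemma~\ref{lem:geometry}(b) for both signs shows that $A^++A^-=0$ almost everywhere near $\theta$. By Morera's theorem, $A^+$ and $-A^-$ continue each other across the real axis. So both are analytic near $\theta$.

In case (2), $B=0$ near $\theta+\sigma\pi$ for the same reason. By \eqref{scatter}, $A^\sigma=-A^{-\sigma}(\cdot+2\sigma\pi)$ near $\theta$, and Morera's theorem applies again.

In case (3), the passage of sign $-\sigma$ from $e$ is in case (2). Hence $A^{-\sigma}$ is holomorphic in a disc about $\theta$, and $A$ is the boundary value of a function holomorphic in a half-disc. Since $(e,e',\sigma)$ is enclosed, Lemma~\ref{lem:geometry}(b) shows that $A$ vanishes on an interval adjacent to $\theta$. The holomorphic function is therefore zero, and $A^\sigma=-A^{-\sigma}$ near $\theta$. This proves the claim.

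It follows that $A$ and $B$ are analytic on the circle $S_p$. Only countably many rays from $p$ meet a conical point. Choose $\theta$ so that the rays of angles $\theta$ and $\theta+\pi$ do not. The corresponding two legs form a whole chain, so one of them is dark by \eqref{H}. Then $A$ or $B$ vanishes on an interval, hence everywhere. Since $\|A\|=\|B\|$, both vanish.
\end{proof}

\begin{lemma}\label{lem:atomic}
For $0<t<T$, the restrictions of $m^\inn_{p,t}$ and $m^\out_{p,t}$ to $\{\beta=0\}$ are purely atomic.
\end{lemma}

\begin{proof}
Along a subsequence, let $m^\pm$ be the semiclassical measure of $A_p^\pm(t,\cdot)$. Multiplication by a smooth function commutes with $\one(D_\theta\geq0)$ up to a compact operator. By Lemma~\ref{lem:focus}, the cross terms between the two signs therefore vanish in the limit. Using \eqref{scatter}, we get
\[
m^\inn_{p,t}=m^++m^-,\qquad m^\out_{p,t}=(\rho_\pi)_*m^++(\rho_{-\pi})_*m^-,
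\]
where $\rho_{\pm\pi}$ is translation in $\theta$. For $\theta$ outside a countable set, the legs with angles $\theta$ and $\theta+\sigma\pi$ form a whole chain, and one of them is dark. By Lemma~\ref{lem:fields}(b), $(\theta,0)\notin\supp m^\sigma$.
\end{proof}

\subsection{Reduction to the model}
The atoms are analysed by a second microlocalization. The device is familiar from the torus \cite{AM}; here the relevant scale is $\sqrt h$.

\begin{lemma}\label{lem:atoms}
For $0<t<T$, the measures $m^\inn_{p,t}$ and $m^\out_{p,t}$ have no atoms on $\{\beta=0\}$.
\end{lemma}

\begin{proof}
A point $(\theta,0)$ determines a leg with an end at $p$ at time $t$. Let $\mathcal E$ be the countable set of legs obtained from it by taking successors and predecessors.

Consider any end of a leg of $\mathcal E$, at a time $t\in(0,T)$, a point $p$ and an angle $\theta$. Attach to it the function $F(\phi)=A_p(t,\theta+\phi)$ if the leg arrives there, and $F(\phi)=B_p(t,\theta+\phi)$ if it leaves. Put
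\[
R_\delta=\psi(\phi/\delta)\,\psi(hD_\phi/\delta).
\]
If $m$ is the corresponding measure, then
\begin{equation}\label{atom}
\lim_{\delta\to0}\lim_{n\to\infty}\|R_\delta F\|^2=m(\{(\theta,0)\}).
\end{equation}
This number is zero if the leg is dark, by Lemma~\ref{lem:fields}(b).

We use the variable $z=2\sin(\phi/2)$, for which $1-\cos\phi=z^2/2$. Let $J$ be the associated isometric change of variables, acting on functions supported near $\phi=0$.

First let $F$ and $F'$ be attached to the two legs of a passage of sign $\sigma$. By \eqref{onesided} and Lemma~\ref{lem:focus}, the sequence $\psi(hD_\phi/\delta)(F'-F)$ tends weakly to $0$ and has only modes of sign $-\sigma$. For fixed small $\delta$, the operator
\[
\one(\sigma D_z>0)\,J\,\psi(\phi/\delta)\,\one(\sigma D_\phi<0):L^2(S_p)\longrightarrow L^2(\R)
\]
is compact. Indeed, near $z=0$ it is a pseudodifferential operator of order $0$ with zero principal symbol, and for large $z$ the kernel of $\one(\sigma D_z>0)$ is $O(1/|z|)$. Hence
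\begin{equation}\label{passage}
\lim_{n\to\infty}\big\|\one(\sigma D_z>0)\,JR_\delta(F'-F)\big\|=0.
\end{equation}

Next let $F$ and $F'$ be attached to the beginning and the end of one leg, at times $t$ and $t+\ell$. Put $\Gamma=e^{-i\ell(1-\cos\phi)/h}$. By Lemma~\ref{lem:fields}(a),
\[
A_q(t+\ell\cos\phi,\theta_q+\phi)=\Gamma^{-1}F'(\phi)+O(\delta^2)\quad\text{in }L^2(|\phi|<4\delta).
\]
Lemma~\ref{lem:fields}(c) then gives $\limsup_n\|R_\delta(F'-\Gamma F)\|=O(\delta^2)$. The operator $\Gamma^{-1}R_\delta\Gamma-R_\delta$ has principal symbol
\[
\psi(\phi/\delta)\big[\psi\big((\beta-\ell\sin\phi)/\delta\big)-\psi(\beta/\delta)\big].
\]
This symbol is bounded. It tends to $0$ with $\delta$ at every point, including the origin. By dominated convergence with respect to the measure of $F$,
\begin{equation}\label{leg}
\lim_{\delta\to0}\limsup_{n\to\infty}\big\|JR_\delta F'-e^{-i\ell z^2/2h}JR_\delta F\big\|=0.
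\end{equation}

There are countably many relations \eqref{atom}--\eqref{leg}. We may therefore choose $\delta_n\to0$ so slowly that all of them hold as single limits with $\delta=\delta_n$. Let
\[
\mathcal Fg(y)=(2\pi)^{-1/2}h^{-1/4}\int e^{-iyz/\sqrt h}g(z)\,dz.
\]
This unitary map turns $\one(\sigma D_z>0)$ into $\one(\sigma y>0)$, and $e^{-i\ell z^2/2h}$ into $V(\ell)$. For $e\in\mathcal E$, choose an end at a time $t\in(0,T)$ and put
\[
w_e=V(-t)\,\mathcal FJR_{\delta_n}F.
\]
By \eqref{leg}, the choice of end changes $w_e$ by $o(1)$. Now \eqref{atom} gives \eqref{M1}, and \eqref{passage} gives \eqref{M2}. Proposition~\ref{prop:model} shows that $\|w_e\|\to0$. By \eqref{atom}, the atoms vanish.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:support}}
If the theorem fails, then $K=\supp\mu$ satisfies \eqref{H}, by Lemma~\ref{lem:geometry}(a). By Lemmas~\ref{lem:atomic} and~\ref{lem:atoms}, the measures $m^\inn_{p,t}$ and $m^\out_{p,t}$ vanish on $\{\beta=0\}$ for $0<t<T$. By Lemma~\ref{lem:fields}(b), the legs with an end in $(0,T)$ form a $\mu$-null set. Any other leg is a chain by itself, and so is dark. Thus $\mu=0$ over $(0,T)$, which contradicts Lemma~\ref{lem:nonzero}.\qed

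\section{Observability}\label{sec:control}

\subsection{Proof of Theorem~\ref{thm:interior}}
We write the wave equation as a unitary group $e^{-itG}$ on the space of Cauchy data $(u,\partial_tu)$, with $u$ taken modulo constants and with the energy norm. Apart from the kernel, which corresponds to $u=ct$, this group is equivalent to $(e^{-it\sqrt\Delta},e^{it\sqrt\Delta})$, and $\partial_tu$ is the sum of the two components. We apply Lemma~\ref{lem:abstract} with the observation $\sqrt a\,\partial_tu$.

Assume \eqref{gcc}. Then $a\not\equiv0$. No eigenvector has zero observation, because eigenfunctions are analytic on the connected set $X^\circ$. Any regular geodesic can be approximated by ones that remain regular for all time. So for small $\varepsilon$, the integral of $a$ is also bounded below along regular geodesics of length $T-2\varepsilon$, and hence along limit geodesics of that length.

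If \eqref{obs} fails, Lemma~\ref{lem:abstract} gives a sequence localized at frequencies $\lambda_n$. After complex conjugation if necessary, $\lambda_n\to+\infty$. The other components are then $O(h^\infty)$, and we obtain a packet with $\sqrt a\,u_n\to0$ in $L^2((\varepsilon,T-\varepsilon)\times X)$. Theorem~\ref{thm:support}, applied after a translation in time, gives a limit geodesic of length $T-2\varepsilon$ on which $a$ vanishes. This is a contradiction.

The converse is the classical beam argument \cite{Ra}. Let $\gamma$ be regular on $[0,T]$, and use flat coordinates along it in which $\gamma(t)=(t,0)$. For small $\delta$,
\begin{equation}\label{beam}
v=h\,\psi\big((x-t)/\delta\big)\,\psi(y/\delta)\,e^{i(x-t)/h}
\end{equation}
defines a function on $X$ at each time, and $(\partial_t^2+\Delta)v=O(h)$ in $L^2$. The exact solution with the same initial data differs from $v$ by $O(h)$ in the energy norm. Insert it in \eqref{obs}, let $h\to0$, and then let $\delta\to0$. This gives $\int_0^Ta(\gamma)\,dt\geq2/C$.

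For a polygon, sufficiency follows by doubling. For necessity, take the odd or even part of \eqref{beam}. By density we may assume that $\gamma(0)\notin\partial\Omega$, so that the beam and its reflection have disjoint supports initially. The energy and the upper bound for the observation then change only by fixed factors.\qed

\subsection{Proof of Theorem~\ref{thm:boundary}}
Away from the vertices, the normal derivative of a Dirichlet wave is bounded in $L^2_{\mathrm{loc}}$ by the energy and the $L^1L^2$ norm of the source \cite{Li}. No eigenfunction has zero Cauchy data on a segment. So Lemma~\ref{lem:abstract} applies to the observation $\sqrt b\,\partial_nu$.

A transversal hit is stable under perturbation. By compactness, the hypothesis therefore holds with $(0,T)$ replaced by $(\varepsilon,T-\varepsilon)$, for some $\varepsilon>0$. If \eqref{bobs} fails, we obtain as before an odd packet on the double, with $\sqrt b\,h\partial_nu_n\to0$ in $L^2$ over this interval. Both Cauchy data of $u_n$ then tend to $0$ locally on $\{b>0\}$.

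At covectors transversal to a side, the wave operator is strictly hyperbolic in the normal direction. Hence $\mu$ vanishes near such covectors over $(\varepsilon,T-\varepsilon)\times\{b>0\}$; this is a local statement at a smooth boundary point \cite{BLR,BG}. It contradicts Theorem~\ref{thm:support}.

Conversely, insert the odd part of \eqref{beam} in \eqref{bobs}. For a dense set of regular trajectories we get
\[
\sum_kb(\gamma(t_k))\sin\vartheta_k\geq c>0,
\]
where $t_k\in[0,T]$ are the times of reflection and $\vartheta_k$ the angles with the sides. The number of nonzero terms is bounded, since $b$ vanishes near the vertices. So one term is bounded below, and this property passes to limit trajectories.\qed

\subsection{Proof of Theorem~\ref{thm:eigen}}
If \eqref{hautus} fails, there are unit vectors $f_n$ and numbers $z_n$ for which its right side tends to $0$. By compactness and unique continuation, $z_n=\lambda_n^2\to\infty$. The projection of $f_n$ to $|\sqrt\Delta-\lambda_n|\leq1$ differs from $f_n$ by $o(1)$. It generates a packet with measure $dt\,\mu_0$, where $\mu_0$ is the semiclassical measure of $f_n$ and vanishes over $\omega$.

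Apply Theorem~\ref{thm:support} on $[-T,T]$ and let $T\to\infty$. We obtain a limit geodesic $\gamma:\R\to X\setminus\omega$ whose lift at regular points lies in $\supp\mu_0$. By hypothesis it is regular and periodic. We exclude this by separation of variables, following Burq and Zworski \cite{BZ}.

The geodesic $\gamma$ lies in a maximal immersed cylinder $(\R/L\Z)_x\times(0,w)_y$ of parallel closed geodesics. Each boundary curve is a limit geodesic through a conical point, so it meets $\omega$. Hence all the closed geodesics with $y$ in some compact interval $I_1$ of positive length meet $\omega$. Choose a compact interval $I\subset(0,w)$ whose interior contains $I_1$ and the height of $\gamma$.

Pull $f_n$ back to $\{y\in I\}$ and put $v=\psi((hD_x-1)/\delta)f_n$. Since $\mu_0$ vanishes near the lifts of the geodesics with $y\in I_1$, we have $\|v\|_{L^2(y\in I_1)}\to0$ for small fixed $\delta$. The Fourier coefficients of $v$ in $x$ solve
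\[
-v_k''-(\lambda^2-k^2)v_k=g_k,\qquad\sum_k\|g_k\|^2_{L^2(I)}\to0.
\]
If $\lambda^2-k^2\geq-R$, variation of constants gives
\[
\|v_k\|_{L^2(I)}\leq C_R\big(\|v_k\|_{L^2(I_1)}+\|g_k\|_{L^2(I)}\big).
\]
If $\lambda^2-k^2<-R$, pair the equation with $\chi^2v_k$, where $\chi$ is a cutoff supported inside $I$. This gives
\[
R\|\chi v_k\|^2\leq C_\chi\big(\|v_k\|^2_{L^2(I)}+\|g_k\|^2_{L^2(I)}\big).
\]
Sum over $k$, let $n\to\infty$, and then let $R\to\infty$. We get $\chi v\to0$. So $\mu_0$ vanishes near the lift of $\gamma$, a contradiction.\qed

\appendix
\section{Reduction to packets}

The following lemma combines frequency localization with the compactness--uniqueness argument of \cite{BLR}.

\begin{lemma}\label{lem:abstract}
Let $G$ be self-adjoint with compact resolvent, and let $\mathcal C$ be bounded from $\operatorname{Dom}G$ to a Hilbert space. Suppose that the forms $O_I(w)=\int_I\|\mathcal Ce^{-itG}w\|^2dt$ are bounded for bounded intervals $I$, and that $\mathcal C$ annihilates no eigenvector of $G$. If $O_{(0,T)}$ is not coercive, then for every $\varepsilon\in(0,T/2)$ there are unit vectors $z_n$ and real numbers $\lambda_n$ such that
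\[
|\lambda_n|\to\infty,\qquad\sup_n\|(G-\lambda_n)^kz_n\|<\infty\ \text{ for all }k,\qquad O_{(\varepsilon,T-\varepsilon)}(z_n)\to0.
\]
\end{lemma}

\begin{proof}
Let $I=(\varepsilon/2,T-\varepsilon/2)$. We first find unit vectors $w_n\rightharpoonup0$ with $O_I(w_n)\to0$. If the null space of $O_I$ has infinite dimension, take an orthonormal sequence in it. Otherwise take unit vectors with $O_{(0,T)}(w_n)\to0$ and $w_n\rightharpoonup w$, so that $O_{(0,T)}(w)=0$. For $\delta<\varepsilon/2$, the span of $\{e^{-isG}w:|s|<\delta\}$ lies in the null space of $O_I$. It is finite dimensional, so it is independent of $\delta$ for small $\delta$, and hence invariant under the group. If $w\neq0$, it contains an eigenvector annihilated by $\mathcal C$. So $w=0$.

Take $\rho\in C_c^\infty(-\varepsilon/2,\varepsilon/2)$ with $\int|\hat\rho|^2=1$, and put $w_{n,\lambda}=\hat\rho(G-\lambda)w_n$. The spectral theorem and Plancherel's theorem give
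\[
\int\|(G-\lambda)^kw_{n,\lambda}\|^2\,d\lambda=c_k,\qquad\int O_{(\varepsilon,T-\varepsilon)}(w_{n,\lambda})\,d\lambda\leq O_I(w_n),
\]
where $c_k=\int\tau^{2k}|\hat\rho(\tau)|^2d\tau$. In particular $\|w_{n,\lambda}\|^2d\lambda$ is a probability measure. The mass it gives to a bounded set tends to $0$, because $\hat\rho(G-\lambda)$ is compact. By Chebyshev's inequality, on a set of probability at least $1/2$ the vector $z=w_{n,\lambda}/\|w_{n,\lambda}\|$ satisfies
\[
\|(G-\lambda)^kz\|^2\leq2^{k+2}c_k\quad(k\geq1),\qquad O_{(\varepsilon,T-\varepsilon)}(z)\leq4\,O_I(w_n).
\]
Choose $\lambda_n$ in this set with $|\lambda_n|\to\infty$.
\end{proof}

\end{document}
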